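# The Gumbel law for the spectral radius of random matrices with independent entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limiting distribution of the spectral radius of a real or complex random matrix with independent centred entries and a general variance profile. The spectral radius, the rightmost eigenvalue and the local edge statistics are those of a Ginibre matrix whose dimension is determined by the Perron vectors of the profile. For flat profiles we need only $8/3+\varepsilon$ moments. The profile need not be flat: it suffices that the associated Markov chain mixes in time $n^{1/2-\varepsilon}$, which includes band matrices of width $n^{3/4+\varepsilon}$. The exponents $8/3$ and $1/2$ are optimal. The proof uses neither Girko's formula nor a local law.

## 1. Introduction

### 1.1 Previous results

Let $X$ be an $n\times n$ matrix with independent centred entries, let $S=(\mathbb E|X_{ij}|^2)$, and let $\varrho$ denote the spectral radius. Alt, Erdős and Krüger [AEK] proved that $|\varrho(X)-\sqrt{\varrho(S)}|\le n^{-1/2+\varepsilon}$ with very high probability. They assumed $S_{ij}\asymp1/n$, bounds on all moments, and anticoncentration.

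Much more is known for the real ($\beta=1$) or complex ($\beta=2$) Ginibre matrix $G_N$, which has i.i.d. Gaussian entries of variance $1/N$. Its eigenvalues satisfy
$$
\mathbb P\Big(\max_i|\lambda_i|\le1+\sqrt{\tfrac{\gamma}{4N}}+\tfrac{x}{\sqrt{4N\gamma}}\Big)\to e^{-\frac\beta2e^{-x}},\qquad \gamma=\log\frac{N}{2\pi\log^2N},\tag{1.1}
$$
$$
\mathbb P\Big(\max_i\operatorname{Re}\lambda_i\le1+\sqrt{\tfrac{\gamma'}{4N}}+\tfrac{x}{\sqrt{4N\gamma'}}\Big)\to e^{-\frac\beta2e^{-x}},\qquad \gamma'=\frac12\log\frac{N}{2\pi^4\log^5N}.\tag{1.2}
$$
See [Ri, RS] for (1.1) and [Be, AP, CESX] for (1.2). For $|z_0|=1$, the points $\sqrt N(\lambda_i-z_0)$ converge to the Ginibre edge process at $z_0$ [BS].

Bordenave and Chafaï conjectured that (1.1) is universal. Cipolloni, Erdős and Xu [CEX] proved this for complex i.i.d. entries under high-moment assumptions, and left the real case open. Local edge universality is known for i.i.d. entries with all moments finite [CES] and for sparse Erdős–Rényi digraphs [He].

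For heavy tails or general profiles, the results I know locate $\varrho(X)$ without giving its distribution [AEK, BCG, Ha]. The recent preprint [B], whose text I have not seen, concerns Poisson and Ginibre statistics for Gaussian block band matrices.

### 1.2 Results

Let $S$ be irreducible, with positive left and right Perron vectors $l,r$ normalized by $\sum_il_ir_i=1$. Put
$$
\widetilde X_{ij}=X_{ij}\sqrt{\frac{r_j}{\varrho(S)\,r_i}},\qquad P_{ij}=\mathbb E|\widetilde X_{ij}|^2,\qquad \pi_i=l_ir_i .
$$
Then $\widetilde X$ is similar to $X/\sqrt{\varrho(S)}$, and $P$ is a stochastic matrix with stationary law $\pi$. Define the *effective dimension* $N$ and the *mixing parameter* $\tau$ by
$$
N=\Big\lfloor\Big(\sum_i\pi_i^2\Big)^{-1}\Big\rfloor,\qquad d_m=\max_{i,j}|(P^m)_{ij}-\pi_j|,\qquad \tau=1+n\sum_{m\ge1}d_m .
$$

We assume the following for a fixed $\kappa\in(0,1/2)$ and all large $n$.

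* **(A1)** Either $X$ is real ($\beta=1$), or $|\mathbb EX_{ij}^2|\le(1-\kappa)S_{ij}$ for all $i,j$ ($\beta=2$).
* **(A2)** $\kappa\le n\pi_i\le1/\kappa$ for all $i$, and $\tau\le n^{1/2-\kappa}$.
* **(A3)** For a fixed $q\in(2,4]$, the matrix $M=(\mathbb E|\widetilde X_{ij}|^q)$ has entries at most $n^{-1-\kappa}$, and row and column sums at most $n^{q/4-1-\kappa}$. If $q>3$, then also $\mathbb EX_{ij}^3=\mathbb EX_{ij}|X_{ij}|^2=0$.

**Theorem 1.** *Assume (A1)–(A3). The eigenvalues $\lambda_1,\dots,\lambda_n$ of $X/\sqrt{\varrho(S)}$ satisfy (1.1) and (1.2), with $N$ the effective dimension. For each fixed $z_0$ with $|z_0|=1$, the point process $\sum_i\delta_{\sqrt N(\lambda_i-z_0)}$ converges in distribution to the Ginibre edge process of class $\beta$ at $z_0$.*

Assumptions (A2) and (A3) hold in the following cases.

1. **Flat profiles.** Suppose $S_{ij}\asymp1/n$ and $\mathbb E|\sqrt nX_{ij}|^q\le C$ for some $q>8/3$. Then $\tau=O(1)$ by Doeblin's argument. We may take $q\le3$, and (A3) follows from $1-q/2<q/4-1$. This includes every matrix of [AEK] that satisfies (A1).

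2. **Band matrices.** Let $S_{ij}=(2W+1)^{-1}\mathbf 1\{|i-j|\le W\}$, with periodic distance and $n^{3/4+c}\le W<n/2$. Suppose $\mathbb E|X_{ij}|^3\le CS_{ij}^{3/2}$. Here $N=n$. The Fourier eigenvalues of $S$ satisfy $|s_k|^2\le(1+c'k^2W^2/n^2)^{-1}$ for $|k|\le n/2$. Hence $\tau\lesssim n/W+\sum_{k\ne0}|s_k|^2/(1-|s_k|)\lesssim n^2/W^2$.

3. **Sparse matrices.** Let $X_{ij}=b_{ij}\xi_{ij}/\sqrt d$ with $d\ge n^c$. Here the $b_{ij}$ are Bernoulli$(d/n)$, and the $\xi_{ij}$ are independent of them, symmetric, of unit variance and of bounded fourth moment. Take $q=4$.

Theorem 1 follows from a comparison in total variation. Put
$$
\eta=N^{-1/2}\log N,\qquad \mathcal E(z)=\exp\big(-\tfrac N2(|z|^2-1)_+^2\big).
$$
Let $K=K_n$ be a compact subset of $\{||z|-1|\le\eta\}$, and let $K^\nu$ be its closed $N^{-1/2-\nu}$-neighbourhood. Call $K$ *thin* if, for every small fixed $\nu>0$,
$$
N\int_{K^\nu}\mathcal E(z)\,d^2z+\mathbf 1_{\beta=1}\sqrt N\,\mathrm{Leb}(K^\nu\cap\mathbb R)\le N^{-\nu+o(1)} .
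$$

**Theorem 2.** *Assume (A1)–(A3) and let $K$ be thin. Let $D_1,\dots,D_k\subset\mathbb C\setminus\{0\}$ be Borel sets with boundaries in $K$. The joint laws of the numbers of eigenvalues in $D_1,\dots,D_k$, for $X/\sqrt{\varrho(S)}$ and for $G_N$, are at total variation distance $O(n^{-c})$ for some $c>0$.*

*Proof of Theorem 1 from Theorem 2.* On the neighbourhoods of the circle in (1.1) we have $\mathcal E=N^{-1/2+o(1)}$, so this circle is thin. Take $D_1$ to be its exterior.

For (1.2), let $t$ be the threshold there. Take $D_1=\{\operatorname{Re}z>t,\ |z|\le1+\eta\}$ and $D_2=\{|z|>1+\eta\}$. Near the chord, $\mathcal E(z)\le N^{-1/4+o(1)}e^{-\sqrt N(\operatorname{Im}z)^2}$. Near the outer circle, $\mathcal E$ is smaller than any power of $N$. So the boundaries are thin. By (1.1), $D_2$ contains no eigenvalue with probability tending to one.

For the last assertion, take finitely many axis-parallel rectangles at scale $N^{-1/2}$ around $z_0$, with no side on the real axis. Their boundaries are thin, and their joint counts determine convergence of the point process. ∎

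**Proposition 3 (optimality).**

*(a) For every $q<8/3$ there is a centred real law, of unit variance and finite $q$-th moment, such that (1.1) fails for the corresponding i.i.d. matrices.*

*(b) For every $c>0$ there are Gaussian matrices satisfying (A1) and (A3), with $\pi$ uniform and $\tau=n^{1/2+c}$, for which (1.1) fails.*

I do not treat the critical exponents themselves, and I do not prove failure for band matrices below width $n^{3/4}$. For Hermitian matrices, the critical moment exponent is $4$ [LY] and the critical band width is $n^{5/6}$ [So]. Mixing conditions for the Hermitian edge appear in [LZ].

### 1.3 Method

Eigenvalue counts are locally constant as long as no eigenvalue lies on $K$. We multiply a function of the counts by a cut-off that keeps the resolvent $R(z)=(z-X)^{-1}$ below $n^{3/4+\varepsilon}$ on $K$. The product is smooth, and every derivative falls on the cut-off. The cut-off itself forces the off-diagonal entries of $R$ to be of size about $n^{-1/4}$, so no local law is needed.

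That the cut-off typically equals one has to be checked only for $G_N$ (§3). We then change the dimension (§4), the profile (§5) and the entry distribution (§6).

Several standard ideas are used:

* Lindeberg replacement [Ch, TV] and smoothed maxima [LLM];
* conditioning on all rows but one [RV];
* recursive moment estimates [LS] and ladder expansions for band matrices [EKYY];
* Kac–Rice formulas for eigenvectors [Fy].

## 2. Cut-offs and resolvent bounds

### 2.1 Conventions

Replace $X$ by $\widetilde X$, so that $S=P$. By (A2), $N\asymp n$ and $N\le n$. Also $\max P_{ij}\lesssim n^{-1/2}$, and $P$ has bounded column sums. Fix $\varepsilon\in(0,\kappa/100)$ and put
$$\Psi=n^{-1/4+\varepsilon}.$$

We write $\|\cdot\|_2$ for the Euclidean and Hilbert–Schmidt norms, and $\|\cdot\|$ for the operator norm. "With very high probability" (w.v.h.p.) means outside an event of probability $O(n^{-D})$ for every $D$. A quantity of that size is *negligible*. We write $Y\prec Z$ if, for every $\xi>0$, $|Y|\le n^\xi Z$ w.v.h.p. We write $a\approx b$ if $a-b=O(n^{-c})$ for some $c>0$.

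Let $h$ be any function of the eigenvalue counts in $D_1,\dots,D_k$ with $|h|\le1$. We must prove that $\mathbb Eh(X)\approx\mathbb Eh(G_N)$, uniformly in $h$. Fix an $n^{-2}$-net $K_0\subset K$ with $O(n^4)$ points.

### 2.2 Cut-offs

Fix a smooth $\phi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For a family of at most $n^7$ matrices $O_\alpha$, put
$$
\operatorname{cut}(O_\alpha)_\alpha=\phi\Big(\sum_\alpha\|O_\alpha\|_2^{2p}\Big),\qquad p=\lceil\log n\rceil .
$$
This equals $1$ if $\max_\alpha\|O_\alpha\|_2\le e^{-4}$, and it vanishes if $\max_\alpha\|O_\alpha\|_2\ge1$.

Suppose the $O_\alpha$ depend on parameters, and let $\partial^I$ be a derivative of bounded order $|I|$. Assume that $\|\partial^JO_\alpha\|_2,\|\partial^J\overline{O_\alpha}\|_2\le\lambda_J$ for all nonempty $J\subset I$, where $\lambda_J\lambda_{J'}\le\lambda_{J\cup J'}$ for disjoint $J,J'$. Then
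$$
|\partial^I\operatorname{cut}(O_\alpha)_\alpha|\lesssim(\log n)^{|I|}\lambda_I.\tag{2.1}
$$
This follows from the chain rule. Indeed, on the support of the cut-off, Hölder's inequality gives $\sum_\alpha\|O_\alpha\|_2^{2p-r}\le n^{7r/2p}=O(1)$ for bounded $r$.

An *envelope* for a random matrix $X$ is a matrix $H$ with bounded row and column sums such that
$$1/n\le H_{ij}\lesssim n^{-1/2},\qquad \mathbb E|X_{ij}|^2\lesssim H_{ij}.$$
Put $A_a=\operatorname{diag}(H_{a\cdot})^{1/2}$ and $B_b=\operatorname{diag}(H_{\cdot b})^{1/2}$. Define
$$
\Lambda=\max_{z\in K_0,\,a,\,b}\|A_aR(z)B_b\|_2,\qquad \chi=\operatorname{cut}\big(A_aR(z)B_b/\Psi\big)_{z,a,b}.
$$
If some $R(z)$ does not exist, set $\Lambda=\infty$ and $\chi=0$. For the constant envelope $H_{ij}=1/n$ we write $\Lambda_0$ and $\chi_0$. Thus $\Lambda_0=\max_{K_0}\|R\|_2/n\le\Lambda$.

On the support of $\chi$ we have $\|R\|\le n\Psi$ on $K_0$, so $X$ has no eigenvalue on $K$. Hence $h$ is locally constant there, and
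$$
h\chi\ \text{ is smooth},\qquad \partial^I(h\chi)=h\,\partial^I\chi.\tag{2.2}
$$
On this support, all derivatives used below are bounded by $n^C$ times a polynomial in Gaussian variables. Bounds that hold w.v.h.p. can therefore be used inside expectations, at negligible cost.

### 2.3 Resolvent entries

The first lemma needs only two moments. Put $\ell=\log^4n$.

**Lemma 4.** *Fix $z\in K_0$, an index $i$, and a deterministic matrix $B$ with $n$ rows and $\|B\|_2\lesssim1$. Let $x$ be a row vector with independent centred entries of variances $s_k\le1$. Assume $x$ is independent of the rows of $X$ other than the $i$-th. Put $\rho_k=\|e_k^*RB\|_2$. Then w.v.h.p. on the event $\{\|R\|\le n,\ \max_k|x_k|\le n\}$,*
$$
\|xRB\|_2\le\ell\Big[\Big(\sum_ks_k\rho_k^2\Big)^{1/2}+\max_k|x_k|\rho_k+\frac1n\Big].
$$

*Proof.* First let $v$ be deterministic with $\|v\|_2\le n^2$, and put $\sigma^2=\sum s_k|v_k|^2$. For $T\ge\sigma$, the sum $\sum_kx_kv_k\mathbf 1\{|x_kv_k|\le T\}$ has variance at most $T^2$, and its mean has modulus at most $\sigma^2/T\le T$. By Bernstein's inequality it is at most $T\log^2n$ in modulus, w.v.h.p. A union bound over dyadic $T\in[n^{-1},n^4]$ gives, w.v.h.p. on $\{\max|x_k|\le n\}$,
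$$
|xv|\lesssim\log^2n\,\big(\sigma+\max_k|x_kv_k|+1/n\big).\tag{2.3}
$$

Next let $v=Ru$, where $u$ is deterministic and $\|u\|_2\le n$. Then $v$ lies on the affine complex line
$$\{v:((z-X)v)_k=u_k\text{ for all }k\ne i\},$$
which is independent of $x$. Condition on this line and apply (2.3) on an $n^{-5}$-net of its intersection with the ball of radius $n^2$. The net has polynomial size, so (2.3) holds for $v=Ru$.

Finally take $u=Bg$, for $\lceil\log^2n\rceil$ independent standard complex Gaussian vectors $g$. W.v.h.p. all of them satisfy $\|Bg\|_2\le n$ and $|e_k^*RBg|\le\rho_k\log n$ for every $k$. W.v.h.p. at least one of them satisfies $|xRBg|\ge\|xRB\|_2$. This proves the lemma. ∎

Give the directed edge $(i,j)$ the weight $\omega_{ij}=4\ell|X_{ij}|$. The weight of a walk is the product of its edge weights. A *path* is a self-avoiding walk, and a path of length zero has weight $1$. Let $\Omega_{ji}$ be the largest weight of a path from $j$ to $i$, and put
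$$\Omega_{j*}=\max_i\Omega_{ji},\qquad\Omega_{*i}=\max_j\Omega_{ji}.$$
Let $\mathcal G$ be the set of matrices for which every cycle, including every loop, has weight at most $1$, and every path has weight at most $1/\Psi$. On $\mathcal G$, erasing cycles shows that every walk from $j$ to $i$ has weight at most $\Omega_{ji}$.

**Lemma 5.** *Let $X$ have independent centred entries and envelope $H$. On the event $\{X\in\mathcal G,\ \Lambda\le C\Psi\}$, for all $z\in K_0$ and all indices,*
$$
\|e_j^*RB_b\|_2\prec\Psi\Omega_{j*},\qquad\|A_aRe_i\|_2\prec\Psi\Omega_{*i},\qquad R_{ji}\prec\Omega_{ji}+\Psi\Omega_{j*}\Omega_{*i}.\tag{2.4}
$$

*Proof.* Use $zR=1+XR$, and apply Lemma 4 to each row of $X$. This gives
$$
\rho_k\le f_k+\tfrac12\max_l\omega_{kl}\rho_l,\qquad f_k=2\|e_k^*B\|_2+C\ell\big(\|A_kRB\|_2+1/n\big).
$$
Multiply by $\Omega_{jk}$, use $\Omega_{jk}\omega_{kl}\le\Omega_{jl}$, and maximize over $k$. We obtain
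$$\rho_j\le\max_k\Omega_{jk}\rho_k\le2\max_k\Omega_{jk}f_k.$$
For $B=B_b$ we have $f_k\lesssim\ell\Psi$, which gives the first bound. The second follows by transposition. For $B=e_i$, the second bound gives $f_k\prec\delta_{ki}+\Psi\Omega_{*i}$, and the third bound follows. ∎

If $X$ is Gaussian, then w.v.h.p. all $\omega_{ij}\le\Psi$, so $X\in\mathcal G$. On $\{\Lambda\le C\Psi\}$ we then have
$$
R_{ij}\prec\delta_{ij}+\Psi,\qquad\|Re_i\|_2+\|e_i^*R\|_2\prec\sqrt n\,\Psi,\qquad \|A_aRe_i\|_2+\|e_i^*RB_b\|_2\prec\Psi.\tag{2.5}
$$

Let $\partial^I=\partial_{k_1l_1}\cdots\partial_{k_rl_r}$, where each factor is one of the two Wirtinger derivatives in the indicated entry. Let $c(I)$ be the size of the multiset intersection of $\{k_1,\dots,k_r\}$ and $\{l_1,\dots,l_r\}$. The function $c$ is superadditive. Each nonzero derivative of $R$ is a sum, over orderings, of terms
$$Re_{k_1}R_{l_1k_2}\cdots R_{l_{r-1}k_r}e_{l_r}^*R.$$
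At most $c(I)$ of the scalar factors are diagonal entries. So (2.1) and (2.5) give, for Gaussian $X$,
$$
\partial^I\chi\prec\Psi^{|I|-c(I)}.\tag{2.6}
$$

## 3. The Ginibre resolvent on a thin set

In this section $R(z)=(z-G_N)^{-1}$.

**Proposition 6.** *If $K$ is thin, then $\mathbb P(\sup_K\|R\|_2>N^{3/4+\varepsilon})\approx0$ for every small fixed $\varepsilon>0$.*

We begin with a pointwise bound.

**Lemma 7.** *Let $||z|-1|\le2\eta$ and $y=N^{-\varepsilon}$. Then $\mathbb P(\|R\|_2\ge t)\lesssim N/t$ for all $t>0$. If $\beta=2$, or if $|\operatorname{Im}z|\ge y^{1/4}\eta$, then*
$$\mathbb P(\|R\|_2\ge N^{3/4+\varepsilon})\lesssim y\,\mathcal E(z)\log^6N+N^{-10}.$$

*Proof.* Orthogonal or unitary invariance and the Paley–Zygmund inequality give
$$\mathbb P(\|R\|_2\ge t)\le12\,\mathbb P(\|Re_1\|_2\ge t/\sqrt{2N}).$$
Let a prime denote deletion of the first row. Put $A=(z-G_N)'$, and let $w$ be a unit vector spanning $\ker A$. The first row $g$ of $G_N$ is independent of $w$, and $\|Re_1\|_2=|zw_1-gw|^{-1}$. Gaussian anticoncentration gives the first claim. Since $gw\prec N^{-1/2}$, for the second claim it suffices to bound $\mathbb P(|w_1|\le2yN^{-1/4})$.

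We use the Gaussian Kac–Rice formula [AW, Theorem 6.2] in charts of $\mathbb{CP}^{N-1}$. With respect to the uniform measure, $w$ has density proportional to
$$
p_{Aw}(0)\ \mathbb E\big[|\det A|_{w^\perp}|^2\ \big|\ Aw=0\big],\tag{3.1}
$$
where $p_{Aw}$ is the density of the Gaussian vector $Aw$.

Let $B$ be a deterministic $m\times m$ matrix, and let $\widehat G$ have independent centred entries of variance $1/N$. Expansion in minors gives
$$\mathbb E|\det(B-\widehat G)|^2=\sum_k(m-k)!\,N^{k-m}\,\mathrm e_k(B^*B),$$
where $\mathrm e_k$ is the $k$-th elementary symmetric function of the eigenvalues. If $B$ has singular values $|z|,\dots,|z|,|z|\sigma$, this equals $\mathsf a+\mathsf b\sigma^2$, where $\mathsf a,\mathsf b>0$ depend only on $m,N,|z|$.

Put $\delta=|z|^2-1$, $\zeta=N^{-1/2}/\log N$ and $\delta_*=\max(\delta,\zeta)$.

*Complex case.* By (3.1), $s=|w_1|^2$ has density proportional to
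$$(1-s)^{N-2}e^{N|z|^2s}(\mathsf a+\mathsf bs).$$
For $s\lesssim\eta$ this is comparable to $e^{N\delta s-Ns^2/2}(\mathsf a+\mathsf bs)$. The exponential is $O(1)$ on $[0,4y^2N^{-1/2}]$, and it is $\gtrsim1/\mathcal E(z)$ on $[\delta_*,\delta_*+\zeta]$. Comparing the masses of these two intervals proves the claim.

*Real case.* Write $z=a+ib$. Since $b\ne0$, almost surely $w$ is not a multiple of a real vector, and $Aw$ is nondegenerate at all other $w$. Up to a phase,
$$w=\cos\theta\,o_1+i\sin\theta\,o_2,\qquad 0<\theta\le\pi/4,$$
with $o_1,o_2$ real and orthonormal. Let $\xi\in\mathbb R^2$ consist of their first coordinates, and put $s=|\xi|^2$. Under the uniform measure, $\theta$ and $\xi$ are independent. Their densities are proportional to $\sin^{N-2}(2\theta)\cos2\theta$ and $(1-s)^{(N-4)/2}$. The first of these comes from the $2\times2$ Wishart eigenvalue density.

Put
$$
Z=\begin{pmatrix}a&-b\tan\theta\\ b\cot\theta&a\end{pmatrix},\qquad\Delta=2|b|\cot2\theta .
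$$
The singular values of $Z$ satisfy $\sigma_+\sigma_-=|z|^2$ and $\sigma_+-\sigma_-=\Delta$. The equation $Aw=0$ reads $(G_No_j)'=\sum_kZ_{jk}o_k'$ for $j=1,2$. Therefore
$$p_{Aw}(0)\propto(\sin2\theta)^{-(N-1)}\exp\big(\tfrac N2(|Z\xi|^2-\Delta^2)\big).$$

An orthonormal basis of $w^\perp$ consists of $(\bar w-w\cos2\theta)/\sin2\theta$ and a real orthonormal basis $O$ of $\{o_1,o_2\}^\perp$. On $\{Aw=0\}$ we have $A\bar w=2ib\,\bar w'$. So the expectation in (3.1) equals $4b^2\mathsf D/\sin^22\theta$, where
$$\mathsf D=\mathbb E\,\big|\det[\bar w',\ zO'-\widehat G]\big|^2.$$
By multilinearity, $\mathsf D$ depends only on the variances of the entries of $\widehat G$. We may therefore take $\widehat G$ complex Gaussian and project onto $(\bar w')^\perp$. The projection of $O'$ has singular values $1,\dots,1,\sigma$, with $\|\bar w'\|_2\,\sigma=|\det[e_1,\bar w,O]|$. Hence
$$
\mathsf D=\mathsf a(1-|w_1|^2)+\mathsf b(\xi_1^2\sin^2\theta+\xi_2^2\cos^2\theta).
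$$
Since $\cos2\theta\,\sin^{-3}(2\theta)\,d\theta\propto\Delta\,d\Delta$, the pair $(\Delta,\xi)$ has density proportional to
$$
\Delta\,\mathsf D\,(1-s)^{(N-4)/2}\exp\big(\tfrac N2(|Z\xi|^2-\Delta^2)\big).\tag{3.2}
$$

We first discard the tails. With $u=\sqrt{1-s}$,
$$|Z\xi|^2-\Delta^2\le s\sigma_+^2-\Delta^2=2|z|^2(1-u)-\big(u\Delta-(1-u)\sigma_-\big)^2.$$
So (3.2) is at most
$$
(\mathsf a+\mathsf b)\;u^2\Delta\,e^{-\frac N2(u\Delta-2(1-u))_+^2}\;e^{(N\delta+6)(1-u)-(N-6)(1-u)^2/2}.
$$
For a large constant $C$, its mass outside $\{s,\Delta\le C\eta\}$ is therefore $(\mathsf a+\mathsf b)$ times a negligible quantity.

Inside this region, the assumption on $b$ gives $\sin^2\theta\gtrsim y^{1/2}$. Thus $y^{1/2}(\mathsf a+\mathsf bs)\lesssim\mathsf D\le\mathsf a+\mathsf bs$. Moreover, (3.2) is comparable to
$$
\Delta\,\mathsf D\exp\big(\tfrac N2(s\delta+s\Delta\cos2\varphi-\Delta^2-s^2/2)\big),
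$$
where $\varphi$ is the angle between $\xi$ and the top right singular vector of $Z$.

Consider the set where $\Delta-\delta_*\in[0,\zeta]$, $s-2\delta_*\in[0,\zeta]$ and $|\varphi|\le1/\log N$. There the exponential is $\gtrsim1/\mathcal E(z)$. So the total mass of (3.2) is
$$\gtrsim y^{1/2}\zeta^3(\mathsf a+\mathsf b\zeta)\big/\big(\mathcal E(z)\log N\big).$$
On the other hand, $|w_1|^2\ge s\sin^2\theta$. Inside the region, $|w_1|\le2yN^{-1/4}$ therefore forces $s\lesssim y^{3/2}N^{-1/2}$. This set has mass $\lesssim\eta^2y^{3/2}N^{-1/2}(\mathsf a+\mathsf b\zeta)$. Dividing the two bounds proves the lemma. ∎

*Proof of Proposition 6.* By the formulas of Ginibre [Gi] and Edelman [Ed], the density of nonreal eigenvalues of $G_N$ is at most
$$\frac N\pi e^{-N|z|^2}\sum_{k<N}\frac{(N|z|^2)^k}{k!}.$$
By Chernoff's bound this is $O(N\mathcal E(z))$ on $K^\nu$. For $\beta=1$, the density of real eigenvalues is $O(\sqrt N)$ [EKS]. Thus $K^\nu$ contains an eigenvalue with probability at most $N^{-\nu+o(1)}$.

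If it contains none, then $\psi(z)=\log_+(\|R(z)\|_2/N^{3/4+\varepsilon})$ is subharmonic near $K^\nu$. Hence
$$\sup_K\psi\le N^{1+2\nu}\int_{K^\nu}\psi\,d^2z.$$
The first part of Lemma 7 gives $\mathbb E\psi(z)\lesssim\mathbb P(\psi(z)>0)\log N+N^{-10}$. The strip excluded in the second part has area $N^{-1-\varepsilon/4+o(1)}$. So the right side of the last display has expectation at most $N^{2\nu-\varepsilon/4+o(1)}$.

Take $\nu=\varepsilon/10$. Markov's inequality gives $\mathbb P(\sup_K\psi>1)\approx0$. Since $\varepsilon$ is arbitrary, the proposition follows. ∎

## 4. Changing the dimension

Let $\Pi=\mathbf 1\pi^T$. Let $X_\Pi$ be the $n\times n$ Gaussian matrix with variances $\Pi_{ij}=\pi_j$. It is real if $\beta=1$ and circularly symmetric if $\beta=2$. The auxiliary Gaussian matrices $G,U,V$ below are of the same type.

**Proposition 8.** *For every small fixed $\varepsilon>0$, we have $\mathbb P(\Lambda_0(X_\Pi)>\Psi)\approx0$ and $\mathbb Eh(X_\Pi)\approx\mathbb Eh(G_N)$.*

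*Proof.* Let $G$ be a $3n\times3n$ Gaussian matrix with variances $1/N$ and columns $g_j$. For $t\in\mathbb R^{3n}$ with bounded coordinates, put
$$\Phi(t)=\mathbb E\,(h\chi_0)(G\operatorname{diag}t).$$
Section 2 applies in dimension $3n$ without change. The transposed form of Lemma 4, with $x=g_j^T$, and (2.5) give $e_k^*Rg_j\prec\Psi$ for all $j,k$, on the support of $\chi_0$. An $r$-th derivative of $R$ in $t$ is a sum of terms
$$Rg_{j_1}(e_{j_1}^*Rg_{j_2})\cdots(e_{j_{r-1}}^*Rg_{j_r})e_{j_r}^*R,$$
each of Hilbert–Schmidt norm $\prec n\Psi^{r+1}$. By (2.1) and (2.2), all $r$-th derivatives of $\Phi$ are $\prec\Psi^r$.

The function $\Phi$ is symmetric, and even in each variable. Write $y_j=t_j^2$, and let $J$ be a set of coordinates of bounded size. The degree-four Taylor polynomial of $\Phi$ at $t_J=0$ depends on $t_J$ only through $\sum_Jy_j$ and $\sum_Jy_j^2$. Call a change of the coordinates in $J$ that preserves these two sums a *move*. A move changes $\Phi$ by $\prec\Psi^5$. An arbitrary bounded change in $J$ changes $\Phi$ by $\prec\Psi$.

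Start with $y_j=N\pi_j$ for $j\le n$ and $y_j=0$ for $j>n$. Then $\sum y_j=N$ and $\sum(y_j^2-y_j)=O(1)$. For some constant $B\ge1$ we have $y_j\le B$, and we can order the indices so that all partial sums of $y_j^2-y_j$ lie in $[-B,B]$.

Reserve $k=\lceil8B\rceil$ zero coordinates as a buffer. Nonnegative numbers in the buffer with sum $s$ can have any sum of squares in $[s^2/k,s^2]$. For $2B\le s\le4B$ this interval contains $[s-B,s+B]$. The following procedure is therefore possible.

1. Give the buffer sum $2B$ and sum of squares $2B$.
2. For each $j\le n$ in turn, make a move on the buffer and $j$ that sets $y_j$ to $0$. Then, as long as the buffer sum is at least $2B+1$, make a move on the buffer and a fresh zero coordinate that sets this coordinate to $1$.
3. Set the buffer to zero.

At the end, exactly $N$ coordinates equal $1$ and the rest vanish. There were $O(n)$ moves, so the total change in $\Phi$ is $\prec n\Psi^5+\Psi\approx0$.

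At both ends, up to a permutation, the matrix has the form $\begin{pmatrix}X_1&0\\X_2&0\end{pmatrix}$, with $X_1=X_\Pi$ or $X_1=G_N$. Its nonzero eigenvalues are those of $X_1$. Let $R_1$ be the resolvent of $X_1$. Since $\|X_2\|=O(1)$ w.v.h.p.,
$$\|R_1\|_2\le\|R\|_2\lesssim\|R_1\|_2+\sqrt n.$$
By Proposition 6 with $\varepsilon/2$, at the Ginibre end $\chi_0=1$ with probability $\approx1$. Taking $h=1$ shows that $\mathbb E\chi_0\approx1$ at the other end too. Both claims follow. ∎

## 5. Changing the variance profile

Let $X^G$ have independent centred Gaussian entries with the same $\mathbb E|X_{ij}|^2$ and $\mathbb EX_{ij}^2$ as $X$. Take $X_\Pi$ independent of $X^G$, and put
$$X_t=\sqrt{1-t}\,X^G+\sqrt t\,X_\Pi,\qquad P_t=(1-t)P+t\Pi.$$
From now on $H_{ij}=P_{ij}+1/n$. This is an envelope for $X$ and for every $X_t$.

**Proposition 9.** $\mathbb E(h\chi)(X^G)\approx\mathbb Eh(G_N)$.

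The sequence $d_m$ is nonincreasing, so $nd_m\le\tau/m$. The sequence $nd_m$ is also submultiplicative. Hence $d_m$ is negligible for
$$m\ge L:=\lceil2\tau\rceil\lceil\log^2n\rceil.$$
By (A2), $|z|^m\asymp1$ for $z\in K$ and $m=O(L)$.

For $\sigma\in\{+,-\}$, write $x^+=x$ and $x^-=\bar x$, and let $\partial^\sigma$ be the corresponding Wirtinger derivative. For independent centred Gaussian variables $x_e$, put
$$C_e^{\sigma\sigma'}=\mathbb Ex_e^\sigma x_e^{\sigma'},\qquad \nabla_e^\sigma=\sum_{\sigma'}C_e^{\sigma\sigma'}\partial_e^{\sigma'}.$$
Two integrations by parts give
$$
\mathbb E\,x_e^\sigma x_{e'}^{\sigma'}f=\delta_{ee'}C_e^{\sigma\sigma'}\,\mathbb Ef+\mathbb E\,\nabla_e^\sigma\nabla_{e'}^{\sigma'}f.\tag{5.1}
$$

### 5.1 Local averages of the resolvent

**Lemma 10.** *For the matrix $X_t$, w.v.h.p. on $\{\Lambda\le\Psi\}$ we have $\Lambda^2\lesssim\Lambda_0^2+n^{-\kappa/5}\Psi^2$.*

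*Proof.* Fix $z\in K_0$ and indices $a,j$. Define the row vectors
$$
\mu=H_{a\cdot},\qquad w=\sum_{0\le m<L}|z|^{-2m-2}\mu P_t^m,\qquad v=w(|z|^2-P_t)=\mu-|z|^{-2L}\mu P_t^L .
$$
We have $PP_t^m=\Pi+(1-t)^m(P^{m+1}-\Pi)$ and $\pi^TP_t=\pi^T$. So the entries of $\mu P_t^m$ are $O(d_{m+1}+1/n)$. It follows that
$$w_i\prec\tau/n,\qquad\|v\|_1\lesssim1,\qquad\|v\|_\infty\lesssim\Psi^2.$$

Let $Z=\sum_iv_i|R_{ij}|^2$. For $i\ne j$ we have $zR_{ij}=\sum_kX_{ik}R_{kj}$. On $\{\Lambda\le C\Psi\}$ this gives
$$
Z=\sum_{i\ne j}w_i\sum_{k,k'}\big(X_{ik}\overline{X_{ik'}}-\delta_{kk'}(P_t)_{ik}\big)R_{kj}\overline{R_{k'j}}+O_\prec(\tau/n).\tag{5.2}
$$

Define $\widetilde\chi$ like $\chi$, with $e^4\Psi$ in place of $\Psi$. Then $\widetilde\chi=1$ on $\{\Lambda\le\Psi\}$. Put $\widehat Z=\widetilde\chi Z/\Psi^2$. By (2.5), every column of $R$ has norm $\prec\Psi$ in $\ell^2(|v|)$. Using $\partial^+_{ik}Re_j=R_{kj}Re_i$ and (2.6), we get the following for $i\ne j$:

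* $\widehat Z$ and its first two derivatives in the entries $(i,k),(i,k')$ are $\prec1$;
* if $k,k'\notin\{i,j\}$, each derivative gains a factor $\Psi$.

Fix an integer $s\ge2$. The derivative $\partial_{ik}\partial_{ik'}\big(R_{kj}\overline{R_{k'j}}\,\widetilde\chi\,\widehat Z^{2s-1}\big)$ is then $\prec|\widehat Z|^{2s-3}$ times
$$
\Psi^4\ \text{ if }k,k'\notin\{i,j\},\qquad\Psi^2\ \text{ if }k,k'\ne j,\qquad1\ \text{ in all cases}.
$$
The weights $w_i(P_t)_{ik}(P_t)_{ik'}$ have total mass $\prec\tau$. The mass of the terms with $i\in\{k,k'\}$ is $\prec\tau\Psi^2$. The mass of those with $j\in\{k,k'\}$ is $\prec\tau/n\le\tau\Psi^4$.

Now insert (5.2) into one factor of $\widehat Z^{2s}$ and apply (5.1). Up to a negligible term,
$$\mathbb E\widehat Z^{2s}\prec\tau\Psi^2\,\mathbb E|\widehat Z|^{2s-3}.$$
Since $s$ is arbitrary, the inequalities of Hölder and Markov give $\widehat Z\prec(\tau\Psi^2)^{1/3}\le n^{-\kappa/4}$. The entries of $\mu P_t^L$ are $O(1/n)$. So, on $\{\Lambda\le\Psi\}$,
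$$
\sum_iH_{ai}|R_{ij}|^2\le\frac Cn\sum_i|R_{ij}|^2+O_\prec(n^{-\kappa/4}\Psi^2).
$$
The same argument, with columns and the vectors $P_t^mH_{\cdot b}$, gives the analogous bound for $\sum_j|R_{ij}|^2H_{jb}$. Applying the two bounds in turn proves the lemma. ∎

### 5.2 A cut-off invariant under row and column operations

Let $U,V$ be $n\times n$ Gaussian matrices, independent of each other and of $X_t$, with $\mathbb E|U_{ij}|^2=1/n$ and $\mathbb E|V_{ij}|^2=\pi_j$. Put
$$
\mathbf X=\begin{pmatrix}X_t&U\\V&0\end{pmatrix},\qquad\mathbf Y_z=\begin{pmatrix}X_t-z&U\\V&0\end{pmatrix}.
$$
For a block matrix $\mathbf Y$, let $\mathcal O(\mathbf Y)=\mathbf Y_{22}-\mathbf Y_{21}\mathbf Y_{11}^{-1}\mathbf Y_{12}$ be its Schur complement. Thus $\mathcal O(\mathbf Y_z)=VRU$. Define
$$
F=\operatorname{cut}\Big(\frac{\log n}{n\Psi}\,\mathcal O(\mathbf Y_z)\Big)_{z\in K_0}.
$$

We regard $F$ as a function of an arbitrary family of matrices indexed by $K_0$. Let $\partial_{kl}^{\sigma,m}$ be the derivative in $\xi^\sigma$, at $\xi=0$, along the family
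$$(\mathbf Y_z+\xi z^{-m}e_ke_l^*)_{z\in K_0}.$$
These operators commute. For $m=0$ they are the derivatives in the entries of $\mathbf X$.

Derivatives of $\mathcal O$ have the same form as those of $R$. The outer factors are now $(VR,\ 1)$ and $\binom{RU}{1}$, and the inner factors are $R\oplus0$. Hence, on the support of $\chi$ and for all superscripts $m=O(L)$, (2.1) and (2.5) give
$$
\partial^IF\prec\Psi^{|I|-c(I)}.\tag{5.3}
$$

W.v.h.p. we have $\|VRU\|_2\asymp\|R\|_2$ on $K_0$. The upper bound holds because $\|U\|,\|V\|=O(1)$. For the lower bound, apply the Paley–Zygmund and Chernoff inequalities to the independent columns of $U$, and then to the independent rows of $V$.

So on the support of $F$ we have $\Lambda_0\lesssim\Psi/\log n$ w.v.h.p. By Lemma 10, w.v.h.p. on this support either $\Lambda>\Psi$ or $\Lambda=o(\Psi)$. In both cases all derivatives of $\chi$ vanish. Write
$$\mathbb E'f=\mathbb E[h\chi f].$$
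We have shown that, when $f$ contains a derivative of $F$ as a factor, Gaussian integration by parts holds for $\mathbb E'$ up to negligible errors. We omit these errors below.

The Schur complement is unchanged by right multiplication by $1+e_iv$, for $i\le n$ and a small row vector $v$. It is also unchanged by left multiplication by $1+ue_j^*$, for $j\le n$ and a small column vector $u$. Consequently,
$$
\mathcal O(\mathbf Y_z+e_iv)=\mathcal O\Big(\mathbf Y_z+\frac{\mathbf Xe_iv}{z-v_i}\Big),\qquad
\mathcal O(\mathbf Y_z+ue_j^*)=\mathcal O\Big(\mathbf Y_z+\frac{ue_j^*\mathbf X}{z-u_j}\Big).
$$
Differentiating twice gives two exact identities, in which all sums run over $1,\dots,2n$. For $i\le n$ and any $j$,
$$
\partial_{ij}^{\sigma,m}\partial_{ij}^{\sigma',m}F=\sum_{k,k'}\mathbf X_{ki}^\sigma\mathbf X_{k'i}^{\sigma'}\,\partial_{kj}^{\sigma,m+1}\partial_{k'j}^{\sigma',m+1}F+2\delta_{ij}\delta_{\sigma\sigma'}\sum_k\mathbf X_{ki}^\sigma\,\partial_{ki}^{\sigma,2m+2}F.\tag{5.4}
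$$
For $j\le n$ and $k,k'\ne j$,
$$
\partial_{kj}^{\sigma,m}\partial_{k'j}^{\sigma',m}F=\sum_{l,l'}\mathbf X_{jl}^\sigma\mathbf X_{jl'}^{\sigma'}\,\partial_{kl}^{\sigma,m+1}\partial_{k'l'}^{\sigma',m+1}F.\tag{5.5}
$$

### 5.3 A mixed difference estimate

Fix $\sigma,\sigma'$. Put $\mathbf C_{kl}=\mathbb E\mathbf X_{kl}^\sigma\mathbf X_{kl}^{\sigma'}$ and $\mathbf S_{kl}=\mathbb E|\mathbf X_{kl}|^2$. The matrix $\mathbf S$ has entries $O(n^{-1/2})$ and bounded row and column sums. Define
$$a_{ij}^m=\mathbb E'\,\partial_{ij}^{\sigma,m}\partial_{ij}^{\sigma',m}F,$$
$$
\mathcal R_{ij}^m=a_{ij}^m-\sum_k\mathbf C_{ki}a_{kj}^{m+1}-\sum_l\mathbf C_{jl}a_{il}^{m+1}+\sum_{k,l}\mathbf C_{ki}\mathbf C_{jl}a_{kl}^{m+2}.
$$

**Lemma 11.** *Uniformly in $m\le2L$, we have $\sum_{i,j\le n}|\mathcal R_{ij}^m|\prec n^2\Psi^6$.*

*Proof.* Apply (5.1) to (5.4). After one integration by parts, the last term of (5.4) contributes $\prec\delta_{ij}\sum_k\mathbf S_{ki}\Psi^{2-2\delta_{ki}}\lesssim\delta_{ij}\Psi^2$. So, for $i\le n$,
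$$
a_{ij}^m-\sum_k\mathbf C_{ki}a_{kj}^{m+1}=b_{ij}^{m+1}+O_\prec(\delta_{ij}\Psi^2),\qquad
b_{ij}^m:=\sum_{k,k'}\mathbb E'\,\nabla_{ki}^\sigma\nabla_{k'i}^{\sigma'}\partial_{kj}^{\sigma,m}\partial_{k'j}^{\sigma',m}F.
$$
It follows that
$$
\mathcal R_{ij}^m=b_{ij}^{m+1}-\sum_l\mathbf C_{jl}b_{il}^{m+2}+O_\prec\big((\delta_{ij}+\mathbf S_{ji})\Psi^2\big).\tag{5.6}
$$
The error terms sum to $\prec n\Psi^2\le n^2\Psi^6$.

In both $b$-terms of (5.6), first consider the summands with $k=j$. The case $k'=j$ is the same. After summing over $i,j$, their total weight is $O(n)$. They have $c(I)\le2$ unless $k'$ equals one of the two column indices. That coincidence reduces the weight by a factor $O(n^{-1/2})$. By (5.3), these summands contribute $\prec n\Psi^2$.

For $k,k'\ne j$, apply $\nabla_{ki}^\sigma\nabla_{k'i}^{\sigma'}$ to (5.5). These operators do not act on row $j$ of $\mathbf X$. Now use (5.1). Its first term cancels the corresponding summand of $\sum_l\mathbf C_{jl}b_{il}^{m+2}$. By (5.3), what remains is in total
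$$
\prec\sum_{i,j,k,k',l,l'}\mathbf S_{ki}\mathbf S_{k'i}\mathbf S_{jl}\mathbf S_{jl'}\,\Psi^{6-c(I)},\qquad I=(jl,\ jl',\ ki,\ k'i,\ kl,\ k'l').
$$
Here $c(I)=2r$, where $r$ is the size of the multiset intersection of $\{j,k,k'\}$ and $\{i,l,l'\}$. If $r$ disjoint equalities are imposed, the total weight is $O(n^{2-r/2})$. To see this, sum in the order $l',l,k',k,j,i$: each equality fixes one summation index. Since $n^{-1/2}\le\Psi^2$, the sum is $O(n^2\Psi^6)$. ∎

### 5.4 Proof of Proposition 9

Let $C$ be the upper left $n\times n$ block of $\mathbf C$, and let $\dot C$ be its derivative in $t$. Write $\langle\Theta,a\rangle=\sum_{i,j\le n}\Theta_{ij}a_{ij}$. Gaussian interpolation gives
$$\frac d{dt}\mathbb E[h\chi F]=\frac12\sum_{\sigma,\sigma'}\langle\dot C,a^0\rangle.$$

Put $\Theta_{uv}=C^u\dot CC^v$ and $m=u+v$. There are two cases.

* If $\beta=1$ or $\sigma\ne\sigma'$, then $C=P_t$ and $\Theta_{uv}=-(1-t)^m(P^{m+1}-\Pi)$. In particular, $\pi^T\Theta_{uv}=0$ and $\Theta_{uv}\mathbf 1=0$.
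* If $\beta=2$ and $\sigma=\sigma'$, then $\mathbf C$ vanishes outside the block $C$. By (A1), $|\Theta_{uv}|\le(1-t)^m(1-\kappa)^{m+1}P^{m+1}$ entrywise.

In both cases, the indices $k>n$ and $l>n$ do not contribute to $\langle\Theta_{uv},\mathcal R^m\rangle$. Writing $f_{u,v}=\langle\Theta_{uv},a^{u+v}\rangle$, we get
$$
\langle\Theta_{uv},\mathcal R^{u+v}\rangle=f_{u,v}-f_{u+1,v}-f_{u,v+1}+f_{u+1,v+1}.
$$
Sum over $0\le u,v<L$. The right side telescopes to $f_{0,0}-f_{L,0}-f_{0,L}+f_{L,L}$, and the last three terms are negligible. Lemma 11 then gives
$$
\langle\dot C,a^0\rangle\prec n^2\Psi^6\sum_{m\ge0}(m+1)(1-t)^m\Big(d_{m+1}+\frac{(1-\kappa)^m}n\Big).
$$
Since $\int_0^1(m+1)(1-t)^m\,dt=1$, the values of $\mathbb E[h\chi F]$ at $t=0$ and $t=1$ differ by
$$\prec n\tau\Psi^6\le n^{-\kappa+6\varepsilon}.$$

At $t=1$, use Proposition 8 and (2.5) with $\varepsilon/2$ and the constant envelope. On an event of probability $\approx1$, they give $R_{ij}\prec\delta_{ij}+n^{-\varepsilon/2}\Psi$. So $\chi=F=1$ with probability $\approx1$.

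Therefore $\mathbb E[h\chi F]\approx\mathbb Eh(G_N)$ at $t=0$. The case $h=1$ gives $\mathbb E(1-F)\approx0$ at $t=0$, so the factor $F$ may be removed. ∎

## 6. Changing the entry distribution

We now prove that
$$
\mathbb E(\mathbf 1_{\mathcal G}h\chi)(X)\approx\mathbb E(\mathbf 1_{\mathcal G}h\chi)(X^G).\tag{6.1}
$$
This implies Theorem 2. Indeed, $X^G\in\mathcal G$ w.v.h.p., so the right side is $\approx\mathbb Eh(G_N)$ by Proposition 9. The case $h=1$ then shows that $\mathbf 1_{\mathcal G}\chi$ may be removed on the left.

Replace the entries one at a time. At the step $(i,j)$, let $Y^0$ be the current hybrid matrix with this entry set to zero. Let $Y=Y^0+xe_ie_j^*$, where $x$ is $X_{ij}$ or $X^G_{ij}$. Put
$$
f(y)=(h\chi)(Y^0+ye_ie_j^*),\qquad\Gamma=n^\varepsilon(\Omega_{ji}+\Psi\Omega_{j*}\Omega_{*i}).
$$
A path that starts at $j$ or ends at $i$ cannot use the edge $(i,j)$. So $\Gamma$ is the same for $Y$ and $Y^0$, and it is independent of $x$.

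Let $T$ be the Taylor polynomial of $f$ at $0$, of degree $s=\lceil q\rceil-1$. By moment matching, $\mathbb E\,\mathbf 1_{\mathcal G}(Y^0)T(x)$ is the same for both choices of $x$.

**Claim.** *With very high probability,*
$$
\big|\mathbf 1_{\mathcal G}(Y)f(x)-\mathbf 1_{\mathcal G}(Y^0)T(x)\big|\lesssim\mathbf 1_{\mathcal G}(Y^0)\,(|x|\Gamma)^q.\tag{6.2}
$$

*Proof.* If $Y^0\notin\mathcal G$, then $Y\notin\mathcal G$ and both sides vanish. Assume $Y^0\in\mathcal G$.

The $r$-th holomorphic derivative of $A_aRB_b$ in the entry $(i,j)$ is
$$r!\,R_{ji}^{r-1}(A_aRe_i)(e_j^*RB_b).$$
By (2.1) and (2.2), the $r$-th derivatives of $f$ are therefore $O(\Gamma^r)$ wherever (2.4) holds for this pair $i,j$. At $y=0$, either $\Lambda(Y^0)>\Psi$ and $T=0$, or Lemma 5 applies to $Y^0$. Hence $|T(x)|\lesssim\sum_{r\le s}(|x|\Gamma)^r$. This proves (6.2) when $|x|\Gamma\ge1$.

Now suppose $|x|\Gamma<1$. A cycle through the edge $(i,j)$ has weight at most $4\ell|x|\Omega_{ji}\le1$. A path through it has weight at most $4\ell|x|\Omega_{*i}\Omega_{j*}\le1/\Psi$. So $Y\in\mathcal G$.

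If both $\Lambda(Y)$ and $\Lambda(Y^0)$ exceed $\Psi$, the left side of (6.2) is zero. Otherwise, Lemma 5 gives (2.4) at one end of the segment from $Y^0$ to $Y$. Changing the entry by $y$ divides $Re_i$, $e_j^*R$ and $R_{ji}$ by $1-yR_{ji}$, by the Sherman–Morrison formula. For $|y|\le|x|$ this factor is $1+o(1)$. So the bounds hold along the whole segment. Taylor's theorem gives the error $O((|x|\Gamma)^{s+1})$, and $s+1\ge q$. ∎

The exceptional event in the claim contributes negligibly to expectations. This follows from Hölder's inequality, since $s<q$ and the coefficients of $T$ are at most $n^C$.

It remains to bound the $q$-th moment of $\Gamma$ on $\{Y^0\in\mathcal G\}$. Take paths realizing $\Omega_{j*}$ and $\Omega_{*i}$. If they share a vertex, exchange their final parts at that vertex. This produces a walk from $j$ to $i$ and one other walk, so $\Psi\Omega_{j*}\Omega_{*i}\le\Omega_{ji}$. Otherwise the two paths are disjoint, and fixed disjoint paths have independent weights.

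In every hybrid matrix, $\mathbb E\omega_{kl}^q\le\widehat M_{kl}$, where $\widehat M=3(4\ell)^qM$. By (A3), the row and column sums of $\widehat M$ are at most $1/2$. Bounding maxima over paths by sums gives
$$
\mathbb E\,\mathbf 1_{\mathcal G}(Y^0)\Gamma^q\lesssim n^{q\varepsilon}\Big(\sum_{m\ge0}(\widehat M^m)_{ji}+\Psi^q\Big).
$$
Multiply by $\mathbb E|x|^q\le3M_{ij}$ and sum over $i,j$. By (A3), the total error is
$$
\lesssim n^{q\varepsilon}\Big(n\max_{i,j}M_{ij}+\Psi^q\sum_{i,j}M_{ij}\Big)\lesssim n^{8\varepsilon-\kappa}.
$$
This proves (6.1), and hence Theorems 2 and 1. ∎

## 7. Proof of Proposition 3

**(a)** We may assume $2<q<8/3$. Choose $t_1=2$ and $t_k\ge e^{t_{k-1}}$. Let $\xi$ be symmetric, with $\mathbb P(|\xi|=t_k)=p_k:=k^{-2}t_k^{-q}$ and the remaining mass at $\pm1$. Then $\mathbb E|\xi|^q<\infty$. Put $v=\mathbb E\xi^2$ and $X_{ij}=\xi_{ij}/\sqrt{nv}$.

Take $n=\lfloor(kp_k)^{-1/2}\rfloor$. With probability $1-O(1/k)$, all $|\xi_{ij}|\le t_{k-1}=O(\log n)$. Conditionally on this event, the $\xi_{ij}$ are i.i.d. and symmetric, with variance
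$$v'\le v-\tfrac12p_kt_k^2=v-n^{4/q-2+o(1)}.$$
Theorem 1 applies to the conditioned matrix. It gives $\varrho(X)\le\sqrt{v'/v}\,(1+\eta)$ with probability tending to one. Since $4/q-2>-1/2$, we get $\varrho(X)\le1-n^{-1/2+c}$ with probability tending to one along this subsequence. So (1.1) fails.

**(b)** Let $n$ be even, and let $P_0$ be the variance profile of a direct sum of two independent copies of $G_{n/2}$. Let $X_t$ be the Gaussian matrix with profile $(1-t)P_0+t\,\mathbf 1\mathbf 1^T/n$. For $t>0$, the law $\pi$ is uniform, $N=n$ and $\tau=1/t$.

Let $K$ be the circle of (1.1) for dimension $n/2$, and let $h$ be the indicator that no eigenvalue lies outside $K$. By Proposition 6, $\mathbb E\chi_0(X_0)\approx1$. Gaussian interpolation and (2.6) give
$$\frac d{dt}\,\mathbb E(h\chi_0)(X_t)\prec n\Psi^2=n^{1/2+2\varepsilon},$$
and the same bound holds with $h$ replaced by $1$.

Take $t=n^{-1/2-c}$ and $\varepsilon<c/4$. Then $\mathbb Eh(X_t)\approx\mathbb Eh(X_0)$. So $\varrho(X_t)-1$ is asymptotic in probability to $\sqrt{\log n/(2n)}$, whereas (1.1) would give $\sqrt{\log n/(4n)}$. ∎
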